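# Global stability of the mean field forest fire

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of the Ráth–Tóth critical forest fire equations converges to the stationary solution. The convergence is exponential, uniform in the initial condition, and holds in relative error uniformly over cluster sizes. No moment assumption is needed. We deduce Crane's conjecture on the stationary state of the finite model, throughout the self-organized critical regime, together with convergence of the cluster shapes, the tagged cluster process and the age distribution. The proof rests on a Lyapunov functional built from an analogue of Ráth's "critical core" for frozen percolation.

## 1. Introduction

The mean field forest fire is a Markov chain on graphs with $n$ vertices. Each absent edge appears at rate $1/n$. Each vertex is struck by lightning at rate $\lambda_n$, and a strike deletes all edges in its cluster. We work in the self-organized critical regime
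$$\lambda_n\to0,\qquad n\lambda_n\to\infty .$$
Let $v^n_k(t)$ be the fraction of vertices in clusters of size $k$. The limiting *critical forest fire equations* are
$$\dot v_k=\frac k2\sum_{l=1}^{k-1}v_lv_{k-l}-kv_k\quad(k\ge2),\qquad \sum_{k\ge1}v_k=1. \tag{1}$$

A **solution** is a family of probability vectors $(v(t))_{t\ge0}$ whose coordinates $v_k$, $k\geq 2$, are continuous and satisfy (1) in integral form. Its burnt mass is
$$\Phi(t)=v_1(t)-v_1(0)+\int_0^tv_1(s)\,ds,$$
and its burning rate is $\varphi=\dot\Phi$, where this exists. The unique stationary solution has $\varphi=1/2$ and is given by
$$w_k=\frac2k\binom{2k-2}{k-1}4^{-k}\asymp k^{-3/2},\qquad \sum_kw_kz^k=1-\sqrt{1-z}.$$

### Previous results

Ráth and Tóth [RT] proved that if $\sum k^3v_k(0)<\infty$, then (1) has a unique solution, which is the limit of $v^n$ at fixed times and is critical after gelation. Crane, Freeman and Tóth [CFT] found the limit of the size of a tagged cluster. Crane, Ráth and Yeo [CRY] found the local limit and the age distribution at fixed times, and allowed certain critical initial data. Crane [C2] proved that the age equation is well posed.

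The long-time behaviour has remained open. An identity in [CFT] shows that the time average of $\varphi$ tends to $1/2$, and I know of no stronger result. Crane [C2, §1.7] records that it is not known whether $w$ is even locally attractive, and asks the same question for the ages. In [C1, Conjecture 1] he conjectures that the stationary finite model concentrates at $w$.

He also constructs the conjectured limits of the cluster of a tagged vertex [C1]:

* The *steady state cluster* has law $\mathcal W$. It is a singleton with probability $1/2$. Otherwise it consists of two independent copies of itself, joined by an edge between uniform vertices. It is rooted uniformly, and its size has law $w$.
* In the *steady state cluster growth process* $\mathcal C(t)$, each vertex is joined at rate $1$ to the root of an independent sample of $\mathcal W$. The process explodes in finite time and then restarts from a singleton. It is stationary with marginal $\mathcal W$.

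### New results

**Theorem 1.** There are absolute constants $C,t_0$ such that every solution of (1) satisfies
$$\Big|\varphi(t)-\frac12\Big|+\sup_{k\ge1}\Big|\frac{v_k(t)}{w_k}-1\Big|\le Ce^{-t}\qquad(t\ge t_0).$$

For a finite connected graph $H$, let $v_H^n$ be the fraction of vertices whose cluster is isomorphic to $H$.

**Theorem 2.** Take arbitrary initial graphs, any sequence $t_n\to\infty$, and $T<\infty$.

(a) $\sup_{0\le t\le T}\|v^n(t_n+t)-w\|_1\to0$ in probability.

(b) For every $H$, $\sup_{0\le t\le T}|v_H^n(t_n+t)-\mathcal W(H)|\to0$ in probability.

(c) The rooted cluster of a uniformly chosen vertex, observed at times $t_n+t$, converges in finite-dimensional distributions to $(\mathcal C(t))_{t\ge0}$.

For the stationary chain these statements therefore hold with $t_n=0$. In particular, Conjecture 1 of [C1] is true.

**Theorem 3.** The limiting age distributions $\pi_t$ of [CRY], recalled in Section 6, converge as $t\to\infty$ to $\frac12\operatorname{sech}^2(a/2)\,da$, in total variation and in the Wasserstein distance $W_1$.

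### The idea

For frozen percolation, Ráth [R], building on [ZEH], inverts the generating function. He calls the reciprocal of the second derivative of the inverse the *critical core*. In suitable coordinates the core is simply translated in time, whatever the burning rate.

In the forest fire the burnt mass returns, and this rigidity fails. We show that a monotonicity replaces it. Put
$$G(t,z)=\sum_kv_k(t)z^k,\qquad G(t,q(t,u))=1-u .$$
Then the Dirichlet energy of the logarithm of the core $-1/q_{uu}$,
$$L(t)=\int_0^1\Big(\frac{q_{uuu}}{q_{uu}}\Big)^2du,$$
is a strict Lyapunov functional. This is shown in Section 3, after the necessary regularity is established in Section 2. The use of characteristics for (1) goes back to [RT].

Below, $C$ and $c$ denote positive absolute constants that may change from line to line.

## 2. Every solution becomes regular

Fix a solution. For $|z|<1$, summing (1) gives
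$$G(t,z)-G(s,z)=-\int_s^t zG_z(1-G)\,dr+z\big(\Phi(t)-\Phi(s)\big). \tag{2}$$
Letting $z\uparrow1$ shows that $\Phi$ is nondecreasing. Since $v_1=1-\sum_{k\ge2}v_k$ is upper semicontinuous, $\Phi$ is right-continuous.

Dividing (2) by $z$ and integrating over $(0,1)$ gives the identity of [CFT]:
$$\Phi(t)-\Phi(s)-\frac{t-s}2=\sum_k\frac{v_k(t)-v_k(s)}k\in(-1,1). \tag{3}$$
As $dv_1=-v_1\,dt+d\Phi$, it follows that
$$v_1(t)>0\quad(t\ge2),\qquad v_1(t)\ge e^{-4}\quad(t\ge4). \tag{4}$$

### Characteristics

A *characteristic* is a solution of $\dot Z=Z(1-G(t,Z))$ with values in $[0,1)$. Characteristics are nondecreasing and do not meet. They extend backwards to time $0$, and forwards until they reach $1$.

Along a characteristic put $U=1-G(t,Z)$ and $Y=U+\Phi Z$. The $k$th coefficient of $G(t,z)-\Phi(t)z$ is $k$-Lipschitz in $t$, so termwise differentiation is justified and gives
$$\dot Z=Z(Y-\Phi Z),\qquad \dot Y=\Phi Z(Y-\Phi Z). \tag{5}$$
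Equivalently,
$$dZ=ZU\,dt,\qquad dU=-Z\,d\Phi. \tag{6}$$

System (5) is a polynomial ODE on the whole plane, with locally bounded measurable coefficients. Its flow maps are therefore real-analytic local diffeomorphisms, and their spatial derivatives are jointly continuous in time and space. Solutions with $Z\ge0$ exist for all later times, because $U$ is nonincreasing. We use (5) to continue characteristics beyond $Z=1$.

On a nonzero characteristic defined up to time $t$, (6) gives $U(r)\ge Z(r)(\Phi(t)-\Phi(r))$. Since $(1/Z)'=-U/Z$, we obtain
$$\frac1{Z(s)}\ge1+\int_s^t\big(\Phi(t)-\Phi(r)\big)\,dr. \tag{7}$$
By (3) and $\int_2^4(a/2-1)\,da=1$, this implies
$$Z(t-4)\le 1/2\qquad (t\geq 4). \tag{8}$$

**Lemma 4.** $\Phi$ is continuous.

*Proof.* Note that $1-G(t-,z)$ decreases to the jump $\Delta\Phi(t)$ as $z\uparrow1$. Suppose $\eta=\Delta\Phi(t)>0$, and choose $s<t$ with $\Phi(t-)-\Phi(s)<\eta/4$. Let $(Z_r(\zeta),U_r(\zeta))$ solve (6), starting from $(\zeta,1-G(s,\zeta))$ at time $s$.

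The $\zeta$ whose characteristics stay below $1$ on $[s,t]$ form an interval $[0,\zeta_*)$. For these $\zeta$ and $s\le r<t$ we have $U_r\ge U_{t-}\ge\eta$. Hence
$$\zeta_*\le e^{-\eta(t-s)}<1,\qquad 1-G(s,\zeta_*)\ge\eta.$$

Take $\zeta$ slightly larger than $\zeta_*$. Then $U_s(\zeta)>3\eta/4$, and the characteristic reaches $1$ at a time $\tau\in(s,t]$. By (6), $U_r>\eta/2$ for $r<\tau$. Thus $1-G(\tau-,z)\ge\eta/2$ for all $z<1$, so $\Delta\Phi(\tau)\ge\eta/2$. The choice of $s$ forces $\tau=t$.

The analytic function $\zeta\mapsto Z_t(\zeta)$ therefore equals $1$ on an interval, and hence on $[0,1)$. This contradicts $Z_t(0)=0$. ∎

Write
$$A=-q_u,\qquad B=-q_{uu}.$$
For $u>0$ and $t\geq 2$ we have $A=1/G_z>0$ and $B=G_{zz}/G_z^3\ge0$, evaluated at $z=q(t,u)$.

**Lemma 5.** For $t>2$, $q(t,\cdot)$ is analytic on the closed interval $[0,1]$, and all its $u$-derivatives are jointly continuous. For $t\ge4$,
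$$A(t,0)=0,\qquad B(t,\cdot)>0,\qquad \varphi(t)=1/B(t,0),$$
and all $u$-derivatives of $q$ are $C^1$ in $t$.

*Proof.* Start (6) at time $0$ from $(\zeta,1-G(0,\zeta))$. Let $[0,\zeta_*(t))$ be the set of $\zeta$ whose characteristics stay below $1$ on $[0,t]$. For $t>2$, (3) and (7) give $\zeta_*(t)<1$. The analytic curve
$$\zeta\mapsto(Z_t(\zeta),U_t(\zeta)),\qquad 0\le\zeta\le\zeta_*(t),$$
parametrizes the graph of $1-G(t,\cdot)$, including its endpoint $(1,0)$.

Its tangent never vanishes, because the flow is a local diffeomorphism. For $\zeta<\zeta_*(t)$ we have $\partial_\zeta U_t=-G_z\,\partial_\zeta Z_t$, so $|\partial_\zeta U_t|\ge v_1(t)|\partial_\zeta Z_t|$. By continuity this inequality also holds at $\zeta_*(t)$. Hence $\partial_\zeta U_t\ne0$ on the closed interval. Lemma 4 and the inverse function theorem, applied to $q(t,\cdot)=Z_t\circ U_t^{-1}$, prove the first assertion.

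Differentiate $G(t,q)=1-u$ in time, using (2) and the chain rule for continuous functions of bounded variation. Then differentiate twice in $u$. This gives
$$
\begin{aligned}
dq&=uq\,dt-qA\,d\Phi,\\
dA&=(uA-q)\,dt+(qB-A^2)\,d\Phi,\\
dB&=(uB+2A)\,dt+(qB_u-3AB)\,d\Phi .
\end{aligned} \tag{9}
$$
In integral form these identities extend by continuity to $u=0$.

Let $A_0,B_0$ denote the values at $u=0$. Since $q(t,0)=1$, the first identity gives $A_0\,d\Phi=0$. The second then gives
$$dA_0=-dt+B_0\,d\Phi,\qquad d(A_0^2)=-2A_0\,dt\le0.$$
By (3), $\Phi(4)>\Phi(2)$. So $A_0$ vanishes at some time in $(2,4)$, and hence at all later times. From then on $B_0\,d\Phi=dt$. In particular $\Phi$ is strictly increasing there.

Finally fix $t\ge4$ and $u\in[0,1]$, and follow the trajectory of (6) ending at $(q(t,u),u)$. At earlier times $U>0$, so $A>0$. Along the trajectory,
$$dB=(UB+2A)\,dt-3AB\,d\Phi.$$
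Since $B\ge0$, variation of constants gives $B(t,u)>0$. Thus $\varphi=1/B_0$ is continuous, and (9) gives the time regularity. ∎

## 3. The Lyapunov functional

For $t\ge4$ define
$$m=\log(\varphi B),\qquad h=m_u=B_u/B,\qquad \Psi(m)=e^m-1-m\ge0.$$
Then $m(t,0)=0$ and $L=\int_0^1h^2\,du$. Dividing the last equation of (9) by $B$ gives
$$(\log B)_t=\varphi qh+u-3\varphi A+2A/B.$$
Differentiate in $u$, using $q_u=-A$ and $(A/B)_u=1-hA/B$:
$$h_t=\varphi qh_u-\Big(\varphi A+\frac{2A}B\Big)h-3(e^m-1). \tag{10}$$

**Proposition 6.** Let $\omega$ be Lipschitz on $[0,1]$, and put $L_\omega=\int_0^1\omega h^2\,du$. For $t\ge4$,
$$
\begin{aligned}
\dot L_\omega={}&-\varphi\,\omega(0)h(t,0)^2-6\,\omega(1)\Psi(m(t,1))\\
&-\int_0^1\Big[\varphi q\omega'+\omega\Big(\varphi A+\frac{4A}B\Big)\Big]h^2\,du+6\int_0^1\omega'\,\Psi(m)\,du .
\end{aligned} \tag{11}
$$
In particular $\dot L\le0$, with equality only if $v(t)=w$.

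*Proof.* Multiply (10) by $2\omega h$. Observe that $2hh_u=(h^2)_u$ and $(e^m-1)h=\partial_u\Psi(m)$. Integrate both terms by parts, using $q(t,0)=1$, $q(t,1)=0$ and $m(t,0)=0$. This gives (11).

For $\omega=1$ every term is nonpositive. Equality forces $h=0$. The boundary conditions then give $q=1-u^2$, which means $v(t)=w$. ∎

**Lemma 7.** $L(9)\le C$.

*Proof.* By (4) and $\dot v_2=v_1^2-2v_2$, both $v_1(5)$ and $v_2(5)$ are at least $c$. So at time $5$, for $0\le z\le1/2$, we have $G_z,G_{zz}\ge c$ and $G_z,G_{zz},G_{zzz}\le C$. Hence
$$B=\frac{G_{zz}}{G_z^3},\qquad h=\frac{3G_{zz}}{G_z^2}-\frac{G_{zzz}}{G_zG_{zz}}$$
are bounded there by absolute constants.

By (8), every characteristic defined up to time $9$ has $Z(5)\le1/2$. Along it, during $[5,9]$, equations (4), (9) and (10) give
$$\frac{d}{dt} B\le B+2e^4,\qquad \frac d{dt}|h|\le3\varphi B+3.$$
Also $\int_5^9\varphi<3$ by (3). Thus $|h(9,\cdot)|\le C$. ∎

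**Proposition 8.** For $t\ge9$,
$$|\varphi(t)-1/2|+|A(t,1)-2|\le Ce^{-1.1t}.$$

*Proof.* Put $\mu(t)=\max_u|m(t,u)|$, so that $\mu\le\sqrt L$. From $\varphi A=\int_0^ue^m$ and $q=\int_u^1A$ we get
$$\varphi A\ge e^{-\mu}u,\qquad A/B\ge e^{-2\mu}u,\qquad \varphi q\ge\tfrac12e^{-\mu}(1-u^2).$$
The same formulas give
$$e^{-\mu}\le2\varphi\le e^\mu,\qquad e^{-2\mu}\le A(t,1)/2\le e^{2\mu}.$$
It therefore suffices to prove $\mu\le Ce^{-1.1t}$.

Take $\omega(u)=\kappa+\min(u,\delta)$, with $\kappa>0$ and $0<\delta<1$. Since $\Psi(m)\le e^\mu m^2/2$ and $m(u)^2\le u\int_0^uh^2$,
$$6\int_0^\delta\Psi(m)\,du\le\frac32e^\mu\int_0^\delta(\delta^2-u^2)h^2\,du.$$
So (11) yields $\dot L_\omega\le-\int_0^1Ph^2\,du$, where
$$P(u)=5e^{-2\mu}u\,\omega(u)+\tfrac12\mathbf 1_{\{u<\delta\}}\big[e^{-\mu}(1-u^2)-3e^\mu(\delta^2-u^2)\big].$$

We use this twice. By Proposition 6 and Lemma 7, $\mu\le M$ on $[9,\infty)$ for an absolute constant $M$. With $\kappa=1$ and $\delta=e^{-M}/4$, the square bracket is at least $\frac34e^{-M}$, so $P\ge c\,\omega$. Hence $\mu(t)\le Ce^{-ct}$.

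Now take $\delta=4/9$. If $\mu=\kappa=0$, then
$$P=6u^2+\tfrac{11}{54}\quad\text{on }[0,\delta),\qquad P\ge\tfrac{20}9\,\omega\quad\text{on }[\delta,1].$$
Since $2.2^2<24\cdot\frac{11}{54}$ and $2.2<\frac{20}9$, the function $P-2.2\,\omega$ has a positive lower bound. It remains positive for a fixed small $\kappa>0$ and all small $\mu$. Thus $\dot L_\omega\le-2.2\,L_\omega$ after an absolute time, and $\mu^2\le L_\omega/\kappa\le Ce^{-2.2t}$. ∎

## 4. Proof of Theorem 1

It remains to estimate the coefficients. We first continue the inverse of $G$ to a large complex disc, and then apply Lagrange inversion.

Let $Q(s,g)=q(s,1-g)$, the inverse of $G(s,\cdot)$. Near $g=0$ write
$$Q=2g-g^2+D,\qquad D(s,g)=\sum_{j\ge1}c_j(s)g^j.$$
By (9),
$$D_s=-\varphi\,(2g-g^2+D)D_g+(1-2\varphi)(1-g)(2g-g^2+D). \tag{12}$$
Proposition 8 gives $|c_1(s)|\le Ce^{-1.1s}$. Also $|G-v_1z|\le|z|^2$ on the unit disc. By (4) and Rouché's theorem, for $s\geq4$ the function $Q(s,\cdot)$ is holomorphic and bounded by $1$ on a disc of absolute radius.

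**Step 1: continuation.** Let $s_0$ be a large absolute constant, fixed below. The constants $C,C_1$ in this step do not depend on it. Put
$$\varepsilon(s)=\tfrac18e^{-(s-s_0)/8}.$$
For large $s_0$ we have $|\varphi-1/2|\le\varepsilon/4$ on $[s_0,\infty)$.

Fix $t\ge2s_0$, and define a radius $r(s)$ on $[s_0,t]$ by
$$\dot r=r(1-r/2-\varepsilon),\qquad r(t)=3/2.$$
Then $r\le3/2$ and $\dot r/r\ge1/8$. So $\int r\le12$. Since also $\int\varepsilon\le1$, integrating $\dot r/r$ gives
$$e^{s-t}\le r(s)\le Ce^{s-t}.$$

For fixed $J$ put
$$X(s)=\sum_{j\le J}|c_j(s)|r(s)^j,\qquad X^\sharp(s)=\sum_{j\le J}j|c_j(s)|r(s)^j.$$
The equation for $c_j$ in (12) involves only $c_1,\dots,c_j$. Hence, almost everywhere,
$$\dot X\le\Big[\frac{\dot r}r-\varphi\Big(2-r-\frac Xr\Big)\Big]X^\sharp+|1-2\varphi|(1+r)(2r+r^2+X).$$
As long as $X\le\varepsilon r$, the square bracket is nonpositive, because
$$\varphi(2-r-\varepsilon)\ge\tfrac12(2-r-\varepsilon)-\tfrac\varepsilon2=1-\tfrac r2-\varepsilon.$$
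In that case $\dot X\le Ce^{-1.1s}e^{s-t}$.

At the initial time, Cauchy's estimates give
$$X(s_0)\le|c_1(s_0)|r(s_0)+Cr(s_0)^2\le Ce^{-t}.$$
Thus, at $s_0$ and for as long as $X\le\varepsilon r$,
$$X(s)\le C_1e^{-t}\le C_1e^{-s}r(s).$$
Choose $s_0$ so that $C_1e^{-s_0}<1/8$. The right side is then strictly below $\varepsilon(s)r(s)$, so by continuity the bound holds on all of $[s_0,t]$. Letting $J\to\infty$, we obtain
$$\sum_j|c_j(t)|(3/2)^j\le C_1e^{-t}. \tag{13}$$

**Step 2: inversion.** By (13), $Q(t,\cdot)$ is holomorphic on $|g|<3/2$. By analyticity it agrees with $q(t,1-g)$ on $[0,1]$. Since $q(t,0)=1$ and $A(t,0)=0$, the function $D(t,\cdot)$ vanishes to second order at $g=1$. It also vanishes at $0$.

The maximum principle, applied to $D/(g(1-g)^2)$, now gives
$$Q=g(2-g)(1+R),\qquad |R(g)|\le Ce^{-t}|1-g|^2\quad(|g|\le1).$$
For large $t$, therefore, $Q$ has no zero in the closed unit disc other than $0$. Lagrange inversion gives
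$$v_k(t)-w_k=\frac1{2\pi ik}\oint_{|g|=1}\frac{(1+R)^{-k}-1}{g^k(2-g)^k}\,dg.$$

Write $g=e^{i\alpha}$ and $\rho=|1-g|=2|\sin(\alpha/2)|$. Then $|2-g|^2=1+2\rho^2\ge e^{\rho^2/2}$. For $t$ larger than an absolute constant,
$$|(1+R)^{-k}-1|\le2k|R|e^{2k|R|}\le Ce^{-t}k\rho^2e^{k\rho^2/8}.$$
Consequently
$$|v_k(t)-w_k|\le Ce^{-t}\int_{-\pi}^{\pi}\rho^2e^{-k\rho^2/8}\,d\alpha\le Ce^{-t}k^{-3/2}.$$
Together with $w_k\asymp k^{-3/2}$ and Proposition 8, this proves Theorem 1. ∎

## 5. Proof of Theorem 2

The limit theorems in [RT] and [CRY] restrict the initial state. We first show that subsequential limits solve (1) for arbitrary initial graphs.

Let $\Phi^n(t)$ be $1/n$ times the total size of the clusters struck during $(0,t]$, including singletons. Put $\sigma_K^n=\sum_{k\ge K}v_k^n$. The next proof uses a truncated mass, a standard device in gelation estimates (compare [EMP]).

**Lemma 9.** Let $b=1+T/2+\lambda_nT$. For any initial graph,
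$$\mathbb E\Phi^n(T)\le b,\qquad \mathbb E\int_0^T(\sigma_K^n)^2\,dt\le\frac{2(1+b)}K+\frac b{n\lambda_n}.$$

*Proof.* Mergers occur at rate at most $n/2$, and each lowers the number of clusters by one. Strikes occur at rate $n\lambda_n$, and a strike on a cluster of size $k$ raises that number by $k-1$. The number of clusters stays in $[1,n]$, which gives the first bound.

Put $\chi^n=\sum_kkv_k^n$. Then $\mathbb E\Phi^n(T)=\lambda_n\mathbb E\int_0^T\chi^n\,dt$. Consider
$$F=\frac1n\sum_{\text{clusters }S}\min(|S|,K)\in[0,1].$$
No merger increases $F$, and a strike increases it by at most the jump of $\Phi^n$. A merger of two clusters of size at least $K$ lowers $F$ by $K/n$. Such mergers have total rate at least $\frac n2((\sigma_K^n)^2-\chi^n/n)$. Hence
$$\frac K2\,\mathbb E\int_0^T\Big((\sigma_K^n)^2-\frac{\chi^n}n\Big)dt\le1+b,$$
which gives the second bound. ∎

### Part (a)

Put $y_1^n=v_1^n-\Phi^n$ and $y_k^n=v_k^n$ for $k\ge2$. For each fixed $k\geq1$, the process $y_k^n$ has drift
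$$\frac k2\sum_{l<k}v_l^nv_{k-l}^n-kv_k^n+O_k(n^{-1}+\lambda_n).$$
Its jumps have size $O_k(1/n)$ and total rate $O(n)$. By Doob's inequality its martingale part tends to zero in probability, uniformly on compact intervals.

Thus the $y_k^n$ are tight with Lipschitz limits. By Lemma 9, the values of the increasing functions $\Phi^n$ are tight too. By Helly's theorem and Skorokhod representation, any subsequence has a further subsequence along which, almost surely:

* $y_k^n\to y_k$ locally uniformly for every $k$;
* $\Phi^n\to\Phi$ at the positive continuity points of a nondecreasing right-continuous function $\Phi$.

Set $v_1=y_1+\Phi$ and $v_k=y_k$ for $k\ge2$. These functions are nonnegative, satisfy the integral equations in (1), and have total mass $M(t)\le1$. Also $\dot y_1=-v_1$ almost everywhere. Letting $n\to\infty$ and then $K\to\infty$ in Lemma 9 gives $M=1$ almost everywhere.

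For every $K$,
$$\frac d{dt}\sum_{k\le K}y_k=\sum_{j+l\le K}lv_lv_j-\sum_{l\le K}lv_l\le0.$$
Hence $M-\Phi$ is nonincreasing, so $M(t)\ge M(s)-(\Phi(s)-\Phi(t))$ for $s>t$. Letting $s\downarrow t$ through times at which $M(s)=1$ gives $M(t)=1$ for every $t$.

So $v$ is a solution, with burnt mass $\Phi-\Phi(0)$. By Lemma 4, $\Phi$ is continuous. The monotone functions $\Phi^n$ therefore converge uniformly on compact subsets of $(0,\infty)$, and so does $v_1^n$.

Since $\|v^n-w\|_1=2\sum_k(w_k-v_k^n)^+$, dominated convergence and Theorem 1 give
$$\limsup_{n\to\infty}\ \mathbb E\sup_{S\le t\le S+T}\|v^n(t)-w\|_1\le Ce^{-S}\qquad(S\ge t_0),$$
for any sequence of random initial graphs. Apply this to the chain restarted at time $t_n-S$, and let $S\to\infty$. ∎

### Part (b)

We use induction on $k=|H|$, simultaneously for all sequences $t_n\to\infty$ and all $T$. The case $k=1$ follows from (a).

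Let $p(H_1,H_2;H)$ be the probability that joining uniform vertices of $H_1$ and $H_2$ produces $H$. For $k\ge2$, the drift of $v_H^n$ is
$$\frac k2\sum_{|H_1|+|H_2|=k}p(H_1,H_2;H)\,v^n_{H_1}v^n_{H_2}-kv_H^n+O_k(n^{-1}+\lambda_n).$$
The error includes edges added inside a cluster. The martingale part vanishes as before.

By the induction hypothesis and the recursion defining $\mathcal W$, the first term converges in probability to $k\mathcal W(H)$, uniformly on $[t_n-S,t_n+T]$. Variation of constants gives
$$\sup_{0\le t\le T}|v_H^n(t_n+t)-\mathcal W(H)|\le e^{-kS}+o_{\mathbb P}(1).$$
Let $S\to\infty$. ∎

### Part (c)

Let $\mathcal C^n(t)$ be the tagged cluster at time $t_n+t$. Fix $K$, $T$ and $\delta\in(0,1)$. Call a state *large* if it has more than $K$ vertices. Both $\mathcal C^n$ and $\mathcal C$ leave the large states only by returning to a singleton.

Delete from each process the time spent in large states, obtaining $\xi^n$ and $\xi$. Then $\xi$ is a finite Markov chain. It follows the growth rule of $\mathcal C$, except that a jump to a large state is replaced by a jump to the singleton.

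While $\mathcal C^n$ is not large, each of its vertices attaches to a uniform vertex of a copy of $H$ at rate $v_H^n+O(K/n)$. The total attachment rate per vertex is $1+O(K/n)$. All other transitions have total rate $O(K^2/n+K\lambda_n)$.

By (b), the initial law of $\xi^n$ converges to that of $\xi$. So do its finitely many jump intensities, uniformly in probability during original time $[0,T+1]$. Couple the jumps at the minimum of their intensities. With probability $1-o(1)$, $\xi^n$ and $\xi$ then agree throughout this period. Sample $\mathcal C$ from its conditional law given $\xi$.

For each process, the expected time deleted from $[0,T+1]$ is $(T+1)\sum_{k>K}w_k+o(1)$. Both deleted times are therefore less than $\delta$, except with probability $O((T+1)K^{-1/2}/\delta)+o(1)$.

On these events, if $t\le T$ and $\mathcal C^n(t)$ is not large, then $\mathcal C^n(t)=\mathcal C(t')$ for some $|t'-t|<\delta$. The stationary process $\mathcal C$ is constant on $[t-\delta,t+\delta]$ with probability $\sum_kw_ke^{-2k\delta}$. Therefore
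$$\limsup_n\mathbb P\big(\mathcal C^n(t)\ne\mathcal C(t)\big)\le\frac{C(T+1)}{\delta\sqrt K}+\sum_kw_k(1-e^{-2k\delta}).$$
Take a union bound over finitely many times, let $K\to\infty$, and then let $\delta\to0$. ∎

## 6. Proof of Theorem 3

The age of a vertex increases at unit rate and is reset to zero when it burns. We use the following result of [CRY], stated in its introduction; see also [C2, Theorem 2].

Let $\pi_0$ be a probability measure on $[0,\infty)$ with finite mean, such that the kernel $a\wedge a'$ has operator norm at most $1$ on $L^2(\pi_0)$. Then the limiting age distribution $\pi_t$ has finite mean. After a finite gelation time it is a weak solution of
$$\partial_t\pi_t+\partial_a\pi_t=-\varphi(t)\theta_t\pi_t+\varphi(t)\delta_0. \tag{14}$$
Here $\varphi$ is the burning rate of a solution of (1), and $\theta_t\ge0$ satisfies
$$\theta_t(a)=\int(a\wedge a')\,\theta_t(a')\,\pi_t(da'),\qquad \int\theta_t\,d\pi_t=1.$$
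In particular, $\theta_t$ is nondecreasing and $1$-Lipschitz, and
$$\theta_t(a)=a-\int_{[0,a]}(a-a')\,\theta_t(a')\,\pi_t(da'). \tag{15}$$

By Theorem 1, choose $t_1$ after gelation so that $1/3\le\varphi\le1$ on $[t_1,\infty)$. For $t_1<s\le t$ put
$$\beta(t,s)=\varphi(t)\theta_t(t-s),\qquad x(t,s)=\int_s^t\beta(r,s)\,dr.$$
Solving the linear transport equation (14) shows that $\pi_t$ has density $p(t,s)=\varphi(s)e^{-x(t,s)}$ at age $t-s$.

Since $\partial_tp=-\beta p$, equation (15) becomes
$$\beta(r,s)=\varphi(r)(r-s)+\int_s^r(\sigma-s)\,\partial_rp(r,\sigma)\,d\sigma.$$
Integrate over $r\in[s,t]$ and use $p(\sigma,\sigma)=\varphi(\sigma)$. This gives
$$x(t,s)=\int_s^t(\sigma-s)\,\varphi(\sigma)e^{-x(t,\sigma)}\,d\sigma.$$
Thus $y(a)=x(t,t-a)$ solves
$$y''=\varphi(t-a)e^{-y},\qquad y(0)=y'(0)=0.$$

As $t\to\infty$, Theorem 1 and continuous dependence give $y(a)\to2\log\cosh(a/2)$ locally uniformly. The density therefore converges pointwise to $\frac12\operatorname{sech}^2(a/2)$, which has integral $1$. Convergence in total variation follows.

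Finally, (15) gives $\theta_t(a)\le a$, and then $\theta_t(1)\ge3/4$. So after time $t_1$ the killing rate in (14) is at least $1/4$ at all ages $a\ge1$. The density at ages $a<t-t_1$ is therefore at most $e^{-(a-1)/4}$. Older ages contribute at most
$$e^{-(t-t_1-1)/4}\Big(t+\int a\,\pi_{t_1}(da)\Big)\longrightarrow 0$$
to the mean. Hence the means converge, which gives convergence in $W_1$. ∎
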